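\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\Se}{\mathsf S}
\newcommand{\uu}{\mathfrak u}
\newcommand{\bl}{{\boldsymbol\lambda}}
\DeclareMathOperator{\mC}{mC}
\DeclareMathOperator{\mS}{mS}
\DeclareMathOperator{\ImC}{ImC}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Rep}{R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
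\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Intersection motivic Chern classes]{Positivity and rigidity of intersection motivic Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine positive building blocks for motivic Chern classes. For an invariant subvariety of a polynomial representation of a product of general linear groups, with arbitrary singularities, the signed motivic Segre class of the intersection complex expands in the classes of the intersection complexes of matrix Schubert varieties. We prove that the coefficients are palindromic polynomials with nonnegative coefficients. We prove the analogous theorem for subvarieties of all flag varieties, also equivariantly. Positivity extends to all mixed Hodge modules. The sign theorems of Pragacz--Weber, Graham, Brion and Anderson--Griffeth--Miller for classes of subvarieties are obtained from extreme coefficients. Finally, we show that a Schubert variety in a Grassmannian is determined, up to translation, by its intersection motivic Chern class.
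\end{abstract}

\maketitle

\section{Introduction}

Schubert classes are singled out in the cohomology of a flag variety by positivity: the class of every subvariety is a nonnegative combination of them. This principle has versions for degeneracy loci and Thom polynomials \cite{FL,PW}, in equivariant cohomology \cite{Gra}, and, for subvarieties with rational singularities, in ordinary and equivariant K-theory \cite{Br,AGM}. The \emph{motivic Chern class} $\mC$ of Brasselet, Sch\"urmann and Yokura \cite{BSY} is a finer invariant, depending on a parameter $y$. Feh\'er, Rim\'anyi and Weber developed its equivariant theory. Following \cite{FR}, they predicted that this theory also has ``atoms'', in which the classes occurring in geometry expand positively, and they proposed the classes of matrix Schubert cells for this role \cite[\S1.2]{FRW}.

We prove that atoms exist. They are given by the intersection complexes of the closures of the cells; the cells themselves obey no general sign rule (Example \ref{ex:cells}). Put $q=-y$. For a closed irreducible subvariety $Y$ of a smooth variety $X$, let $\ImC(Y)$ be the motivic Chern class of the intersection complex of $Y$, normalized to be $\mC(Y)$ for smooth $Y$. Signs disappear from the statements if we use the Segre version
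\[
\Se(Y)=(-1)^{\codim Y}\,\frac{\ImC(Y)}{\lambda_y(T^*X)}.
\]
The next three subsections describe the results.

\subsection{Degeneracy loci}
Let $V$ be a polynomial representation of $L=\prod_{i=1}^r\GL(E_i)$, for example a space of tensors or of jets of maps. Let $\I_\lambda(E)$ be the equivariant class $\Se$ of the matrix Schubert variety given by a partition $\lambda$. In Theorem \ref{thm:atoms} we prove that \emph{every} irreducible $L$-invariant closed subvariety $Y\subset V$ satisfies
\[
\Se(Y)=\sum_{\lambda^1,\dots,\lambda^r}a_{\lambda^1,\dots,\lambda^r}(q)\,\I_{\lambda^1}(E_1)\cdots\I_{\lambda^r}(E_r),
\qquad a_{\lambda^1,\dots,\lambda^r}\in\N[q],
\]
with palindromic coefficients. The initial terms give the Schur expansion of the Thom polynomial of $Y$. At $q=0$ we get the expansion of its K-theoretic counterpart in Grothendieck polynomials. For a torus we also prove a finite positive formula (Theorem \ref{thm:newton}), which adds a sign rule to the Newton polytope property of \cite{FRW}.

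\subsection{Flag varieties and matrix Schubert varieties}
Let $Y\subset G/P$ be a torus invariant subvariety, and let $\alpha_1,\dots,\alpha_r$ be the simple roots, written multiplicatively. In Theorem \ref{thm:flag} we prove
\[
\Se(Y)=\sum_w c_w\,\Se(X_w),\qquad c_w\in\N[q][[x_1,\dots,x_r]],\qquad x_i=\frac{1-\alpha_i}{\alpha_i-q}.
\]
Without the torus the statement holds for all subvarieties, with $c_w\in\N[q]$. Theorem \ref{thm:matrix} is the version for the representation $\Hom(\C^k,\C^n)$ of \cite[\S7]{FRW}.

All these positivity statements hold for arbitrary mixed Hodge modules, with $\N[q^{\pm1}]$ in place of $\N[q]$. Thus they also apply to the ordinary motivic Chern classes of local complete intersections and of complements of divisors.

\subsection{Rigidity of Schubert varieties}
Many Schubert varieties deform to subvarieties which are not Schubert varieties; see \cite{Ho,Co} for the study of this phenomenon in Grassmannians. Neither the cohomology class nor the class of the structure sheaf detects a flat deformation. In Theorem \ref{thm:rigid} we prove that a subvariety of a Grassmannian having the same class $\ImC$ as a Schubert variety is a translate of that Schubert variety.

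\subsection{The method and earlier work}
Hirschowitz \cite{Hi} degenerated cycles to Borel invariant ones, and Graham \cite{Gra} found an equivariant form of this argument. Flat limits of subschemes are in general nonreduced, and the proofs in K-theory \cite{Br,AGM} use transversality and vanishing theorems instead. We degenerate the Hodge module of a subvariety (Theorem \ref{thm:deg}). The limit is again a mixed Hodge module, so positivity comes from its Jordan--H\"older series.

The degeneration is modeled on the geometric Jacquet functor of Emerton, Nadler and Vilonen \cite{ENV}; see also \cite{AM}, where the unipotent group action on that functor is constructed. The compatibility of motivic Chern classes with nearby cycles is due to Sch\"urmann \cite{Sc2}, and we include a proof of the equivariant form that we need. The classes $\ImC(X_w)$ were related to the Kazhdan--Lusztig basis in \cite{LSZZ}. The closest earlier positivity results concern Chern--Schwartz--MacPherson classes. They are the effectivity of signed Segre--MacPherson classes \cite{AMSS}, and the sign of the Euler characteristic of a general intersection of Schubert cells \cite{SSW}. Our positivity is also of Segre type. It does not address the positivity of Chern classes of Richardson cells conjectured in \cite{Ku}.

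\section{The motivic Chern class of a mixed Hodge module}

Varieties are complex and quasi-projective. Ambient varieties are smooth and irreducible, and groups acting on them are connected and linear algebraic. We write $K^G(X)$ for the Grothendieck group of equivariant coherent sheaves and $\Rep(G)=K^G(\mathrm{pt})$. For a representation $V$ we identify $K^G(V\times X)$ with $K^G(X)$, see \cite[5.4.17]{CG}.

\subsection{Mixed Hodge modules}
A mixed Hodge module $M$ on $X$ has an underlying perverse sheaf, and an underlying holonomic left $\mathcal D$-module $\mathcal M$ with a good filtration $F_\bullet\mathcal M$. We index the filtration so that $\Q^H_X[\dim X]$ has $\gr^F_0=\OO_X$. We use the following properties \cite{Sa1,Sa2}.

\begin{description}
\item[M1] Mixed Hodge modules form an abelian category whose objects have finite length, and the functors $M\mapsto\gr_p^F\mathcal M$ are exact. A simple object has irreducible support, is the intermediate extension of its restriction to any open set meeting the support, and has a semisimple perverse sheaf.
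\item[M2] For a smooth map $f$ of relative dimension $d$, the functor $f^\dagger=f^*[d]$ is exact, and $f^\dagger M$ has the filtration $f^*F_\bullet\mathcal M$. Exterior products are exact and carry the product filtration.
\item[M3] If moreover $f$ is surjective with connected fibers, then $f^\dagger$ is fully faithful. Its essential image is closed under subquotients, and membership in it can be tested on the perverse sheaf.
\end{description}
Property M3 follows from the same statement for perverse sheaves \cite[4.2.5--4.2.6]{BBD}, because the adjunction maps between $f^\dagger$ and $H^{-d}f_*$ are morphisms of mixed Hodge modules.

Let $G$ act on $X$. We call $M$ \emph{equivariant} if its pullbacks to $G\times X$ by the action and by the projection are isomorphic. By M3 this condition depends only on the perverse sheaf and passes to subquotients. Also by M3, there is a unique such isomorphism which is the identity along $\{1\}\times X$. It satisfies the cocycle condition and commutes with all morphisms. Hence the $\gr_p^F\mathcal M$ are equivariant coherent sheaves, functorially in $M$.

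\subsection{The classes $\Se$ and $\mC$}
\begin{definition}
For a $G$-equivariant mixed Hodge module $M$ on $X$ put
\[
\Se(M)=\sum_p[\gr^F_p\mathcal M]\,q^{-p}\in K^G(X)((q^{-1})),
\]
\[
\mC(M)=(-1)^{\dim X}\lambda_{-q}(T^*X)\,\Se(M).
\]
\end{definition}

The coefficient of $q^p$ in $\mC(M)$ is the class of the graded piece $\gr^F_{-p}$ of the de Rham complex. So $\mC(M)$ is a Laurent polynomial in $q$, and it is the motivic Chern class of \cite{BSY,Sc1}. By M1 and M2, the class $\Se$ is additive in exact sequences and
\begin{equation}\label{eq:functorial}
\Se(f^\dagger M)=f^*\Se(M),\qquad \Se(M\boxtimes M')=\Se(M)\boxtimes\Se(M').
\end{equation}
Tate twists multiply $\Se(M)$ by powers of $q$.

For a closed irreducible invariant $Y\subset X$, let $\IC_Y$ be the intermediate extension of $\Q^H[\dim Y]$ from the smooth locus. We write $\Se(Y)=\Se(\IC_Y)$ and $\ImC(Y)=(-1)^{\dim Y}\mC(\IC_Y)$. The formation of $\IC_Y$ commutes with smooth pullbacks and with products.

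\subsection{The basic calculation}
Let a torus act on $\C$ with weight $\alpha$. Then
\begin{equation}\label{eq:x}
x_\alpha:=\Se(\{0\})=-\frac{1-1/\alpha}{1-q/\alpha}=\frac{1-\alpha}{\alpha-q}
=\sum_{p\ge1}(\alpha^p-\alpha^{p-1})q^{-p}.
\end{equation}
These elements satisfy
\begin{equation}\label{eq:fgl}
\alpha\,(1+x_\alpha)=1+qx_\alpha,\qquad
x_{\alpha\beta}=\frac{x_\alpha+x_\beta+(1+q)x_\alpha x_\beta}{1-qx_\alpha x_\beta}.
\end{equation}

\subsection{Cellular varieties}
Let $A=\Z[q,(1-q)^{-1}]\subset\Z((q^{-1}))$. In the next lemma there is no group action.

\begin{lemma}\label{lem:cell}
Suppose that a smooth variety $Z$ has a filtration by closed subsets whose successive differences are affine spaces, and that the closures $Z_i$ of these cells have rational singularities. Then the classes $\Se(Z_i)$ form an $A$-basis of $K(Z)\otimes A$. Let $Y\subset Z$ be closed and irreducible, let $\pi:\widetilde Y\to Y$ be a resolution, and put $d_i=\dim Y-\dim Z_i$. Then $\Se(Y)=\sum_i a_i\Se(Z_i)$ with $a_i\in A$, and
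\[
a_i(q)=q^{d_i}a_i(1/q),\qquad
\pi_*[\OO_{\widetilde Y}]=\sum_i(-1)^{d_i}a_i(0)[\OO_{Z_i}].
\]
\end{lemma}

\begin{proof}
Let $d$ and $c$ be the dimension and the codimension of $Y$. Let $D$ be Grothendieck duality, extended by $q\mapsto1/q$. The transformation $\mC$ commutes with duality \cite[Cor.~5.19]{Sc1}, and the dual of $\IC_Y$ is $\IC_Y(d)$. Hence
\begin{equation}\label{eq:dual}
D\ImC(Y)=q^{-d}\ImC(Y).
\end{equation}
The first nonzero step of the filtration of $\IC_Y$ is $F_c$, and $\omega_Z\otimes F_c=\pi_*\omega_{\widetilde Y}$, see \cite{Sa3}. So the highest term of $\ImC(Y)$ is $(-q)^d[\pi_*\omega_{\widetilde Y}]$. By \eqref{eq:dual} and Grauert--Riemenschneider vanishing, $\ImC(Y)$ is a polynomial in $q$ with constant term $\pi_*[\OO_{\widetilde Y}]$.

The classes $[\OO_{Z_i}]$ form a basis of $K(Z)$ compatible with the filtration by dimension of support. Restriction to the smooth locus of $Y$ shows that $\ImC(Y)=(1-q)^d[\OO_Y]$ modulo classes of smaller dimension. Thus the classes $\ImC(Z_i)$ form a basis of $K(Z)\otimes A$. The class $\ImC(Z)=\lambda_{-q}(T^*Z)$ is a unit of this ring, since it differs from $(1-q)^{\dim Z}$ by a nilpotent element. This proves the claims about the basis and about $a_i\in A$. Setting $q=0$ gives the formula for $\pi_*[\OO_{\widetilde Y}]$.

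Finally, divide \eqref{eq:dual} by the same identity for $Z$. We find that the ring involution $[\mathcal E]\mapsto[\mathcal E^*]$, $q\mapsto1/q$ multiplies $\Se(Y)$ by $q^c$. The same holds for each $Z_i$, and comparing coefficients gives $a_i(q)=q^{d_i}a_i(1/q)$.
\end{proof}

\section{Degeneration of mixed Hodge modules}

\subsection{Nearby cycles}
For a mixed Hodge module $N$ on $\C^*\times Z$, let $\psi N$ be the mixed Hodge module of nearby cycles on $Z$ for the coordinate $t$ of $\C^*$. All eigenvalues of the monodromy are included. The functor $\psi$ commutes with smooth pullbacks over $\C$. The following is an equivariant form of the specialization theorem of \cite{Sc2}.

\begin{lemma}\label{lem:psi}
Let $L$ act on $Z$, and trivially on $\C^*$. If $N$ is $L$-equivariant, then so is $\psi N$, and
\[
\Se(\psi N)=\Se(N)|_{t=1}\quad\text{in } K^L(Z)((q^{-1})).
\]
\end{lemma}

\begin{proof}
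Equivariance follows from the compatibility with smooth pullbacks. Let $\mathcal N$ be the filtered $\mathcal D$-module of the direct image of $N$ to $\C\times Z$. Let $V^\bullet$ be its decreasing Kashiwara--Malgrange filtration, indexed so that $t\partial_t-\beta$ is nilpotent on $\gr_V^\beta$. It is canonical, hence $L$-stable. By the definition of Hodge modules \cite[3.2.1, 5.1.3]{Sa1}, \cite[\S2]{Sa2}, the maps
\begin{equation}\label{eq:V}
t:F_pV^\beta\mathcal N\longrightarrow F_pV^{\beta+1}\mathcal N
\end{equation}
are bijective for $\beta>-1$, and the filtered $\mathcal D$-module of $\psi N$ is $\bigoplus_{-1<\beta\le0}\gr_V^\beta\mathcal N$ with the induced filtration.

Consider the equivariant coherent sheaf $\mathcal E_p=\gr^F_pV^{>-1}\mathcal N$ on $\C\times Z$. Over $\C^*\times Z$ it equals $\gr_p^F\mathcal N$. By \eqref{eq:V}, multiplication by $t$ is injective on $\mathcal E_p$, with cokernel $\gr^F_p(V^{>-1}\mathcal N/V^{>0}\mathcal N)$. This cokernel is filtered by the sheaves $\gr^F_p\gr_V^\beta\mathcal N$ for $-1<\beta\le0$. So the coefficients of $q^{-p}$ on the two sides are the K-theoretic restrictions of $[\mathcal E_p]$ to $t=0$ and to $t=1$. They agree, because both restriction maps are inverse to the pullback $K^L(Z)\to K^L(\C\times Z)$.
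\end{proof}

\subsection{The degeneration theorem}
Let $U$ be a unipotent group whose Lie algebra has a positive grading $\uu=\bigoplus_{j\ge1}\uu_j$. In our applications $U$ is a maximal unipotent subgroup of a reductive group, graded by the height of roots. Let $L$ act on $U$ by automorphisms preserving the grading, and put $H=L\ltimes U$. We let $H$ act on $\uu$ \emph{through the quotient} $L$.

\begin{theorem}\label{thm:deg}
Let $X$ be a smooth $H$-variety, and let $M$ be an $L$-equivariant mixed Hodge module on $X$. Then there is an $H$-equivariant mixed Hodge module $M_0$ on $\uu\times X$ such that
\[
\Se(M_0)=\Se(M)\quad\text{in } K^L(X)((q^{-1})).
\]
\end{theorem}

\begin{proof}
We identify $U$ with $\uu$ by the exponential map, which is $L$-equivariant. For $t\in\C$ let $\delta_t$ be the endomorphism of the group $U$ acting on $\uu_j$ by $t^j$. It commutes with $L$ and is invertible for $t\neq0$, while $\delta_0$ is trivial. The formulas
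\[
l\cdot(t,u,x)=(t,\,lul^{-1},\,lx),\qquad
v\cdot(t,u,x)=(t,\,u\,\delta_t(v)^{-1},\,vx)
\]
for $l\in L$ and $v\in U$ define an action of $H$ on $\C\times U\times X$ preserving $t$. On the fiber $t=0$ it is the action in the statement.

The map
\[
a:\C^*\times U\times X\to X,\qquad a(t,u,x)=\delta_t^{-1}(u)\,x
\]
is smooth, $L$-equivariant and $U$-invariant. Hence $a^\dagger M$ is $H$-equivariant. Put $M_0=\psi(a^\dagger M)$. The action and the projection $H\times\C\times U\times X\to\C\times U\times X$ are smooth maps over $\C$, so $M_0$ is $H$-equivariant. By Lemma \ref{lem:psi} and \eqref{eq:functorial}, the class $\Se(M_0)$ is the pullback of $\Se(M)$ by $(u,x)\mapsto ux$. Restriction to $u=1$ finishes the proof.
\end{proof}

\subsection{Actions with finitely many orbits}
Let $L'\subset L$ be a connected normal subgroup acting trivially on $U$. Then $\Gamma=L'\times U$ is a normal subgroup of $H$.

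\begin{theorem}\label{thm:orbits}
Suppose that $\Gamma$ has finitely many orbits $\Omega$ on the smooth $H$-variety $X$, and that its stabilizers are connected. Let $R$ be a representation of $L/L'$, and let $M$ be an $L$-equivariant mixed Hodge module on $R\times X$. Then
\[
\Se(M)=\sum_\Omega\Se(N_\Omega)\,\Se(\overline\Omega),
\]
where the $N_\Omega$ are $L$-equivariant mixed Hodge modules on the representation $\uu\oplus R$. If $L$ acts trivially on $\uu\oplus R$, then $\Se(N_\Omega)\in\N[q^{\pm1}]$.
\end{theorem}

\begin{proof}
The connected group $H$ permutes the finitely many orbits $\Omega$, so it preserves each of them. Put $V=\uu\oplus R$, and apply Theorem \ref{thm:deg} to $R\times X$. We obtain an $H$-equivariant module $M_0$ on $V\times X$, where $\Gamma$ acts only on $X$. By additivity and \eqref{eq:functorial}, it is enough to write each simple subquotient $Q$ of $M_0$ as $N\boxtimes\IC_{\overline\Omega}$ with $N$ equivariant for $L$.

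Choose $\Omega$ such that $V\times\Omega$ contains the generic point of the support of $Q$. Then $Q$ is the intermediate extension of an $H$-equivariant mixed Hodge module $Q'$ on $V\times\Omega$. Fix $x\in\Omega$, and consider the orbit map and the projection
\[
V\times\Gamma\xrightarrow{\ o\ }V\times\Omega\xrightarrow{\ p\ }V.
\]
Put $N=Q'|_{V\times\{x\}}[-\dim\Omega]$. Equivariance of $Q'$ gives $o^\dagger Q'\simeq(p\circ o)^\dagger N$. In particular the complex $N$ is a single mixed Hodge module. The fibers of $o$ are connected, so $Q'\simeq p^\dagger N$ by M3. Applying M3 to $\mathrm{id}_L\times p$, we see that $N$ is $L$-equivariant. Exterior product with $N$ is exact and commutes with both direct images along $\Omega\subset X$. Therefore it commutes with intermediate extension, and $Q\simeq N\boxtimes\IC_{\overline\Omega}$.

Suppose that $L$ acts trivially on $V$. By uniqueness of the equivariant structure, it acts trivially on $\gr_p^F\mathcal N$. The class of this sheaf in $K^L(V)=\Rep(L)$ is then its generic rank. These ranks are nonnegative and have a finite sum, since a holonomic module is a vector bundle on a dense open set.
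\end{proof}

\section{Polynomial representations}

\subsection{The atoms}
Let $E$ be a vector space of dimension $e$. Let $\lambda$ be a partition with $\lambda_1\le e$, having $\ell(\lambda)$ parts. For $n\ge e+\ell(\lambda)$ consider the matrix Schubert variety
\[
Z_\lambda=\{\phi\in\Hom(\C^n,E):\ \dim\ker(\phi|\C^{e+j-\lambda_j})\ge j\ \text{ for }1\le j\le\ell(\lambda)\},
\]
where $\C^m$ is spanned by the first $m$ basis vectors. It is irreducible of codimension $|\lambda|$. Its fundamental class is a Schur polynomial, and the class of its structure sheaf is a Grothendieck polynomial.

\begin{definition}
Let $\I_\lambda(E)=\Se(Z_\lambda)\in\Rep(\GL(E))((q^{-1}))$. For $L=\prod_{i=1}^r\GL(E_i)$ and a tuple $\bl=(\lambda^1,\dots,\lambda^r)$ with $\lambda^i_1\le e_i=\dim E_i$, put $\I_\bl=\prod_i\I_{\lambda^i}(E_i)$ and $|\bl|=\sum_i|\lambda^i|$.
\end{definition}

By \eqref{eq:functorial} these classes do not depend on $n$. If $E$ is a line of weight $\alpha$, then $\I_{(1^j)}(E)=x_\alpha^j$.

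For $n\ge\max e_i$, let $W_n\subset\bigoplus_i\Hom(\C^n,E_i)$ be the set of tuples of surjective maps. The group $L$ acts freely on $W_n$, and $\Gr_n=W_n/L$ is a product of Grassmannians. Extension by zero embeds $W_n$ in $W_{n+1}$. The ring
\[
\widehat\Rep(L)=\varprojlim_n K(\Gr_n)\otimes\Q(q)
\]
is the completion of $\Rep(L)\otimes\Q(q)$ at the augmentation ideal. For every representation $V$ the class $\lambda_{-q}(V^*)$ is invertible in it. So it contains $\Se(N)$ for all equivariant mixed Hodge modules $N$ on $V$.

If $\ell(\lambda^i)\le n-e_i$ for all $i$, then $\I_\bl$ maps to the class $\Se$ of a Schubert variety of $\Gr_n$. Every Schubert variety occurs exactly once in this way. The remaining $\I_\bl$ map to zero. Indeed, if $\ell(\lambda^i)>n-e_i$, then no point of $W_n$ satisfies the condition with $j=n-e_i+1$ in the definition of $Z_{\lambda^i}$. By Lemma \ref{lem:cell}, every element of $\widehat\Rep(L)$ is thus uniquely a series in the $\I_\bl$ with coefficients in $\Q(q)$.

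\subsection{The positivity theorem}
A representation of $L$ is \emph{polynomial} if it is a quotient of a finite direct sum of tensor products $\bigotimes_iE_i^{\otimes d_i}$.

\begin{theorem}\label{thm:atoms}
Let $V$ be a polynomial representation of $L$, and let $N$ be an $L$-equivariant mixed Hodge module on $V$. Then
\[
\Se(N)=\sum_\bl a_\bl(q)\,\I_\bl\qquad\text{with }a_\bl\in\N[q^{\pm1}].
\]
If $N=\IC_Y$, then $a_\bl\in\N[q]$ and $a_\bl(q)=q^{|\bl|-\codim Y}a_\bl(1/q)$.
\end{theorem}

\begin{proof}
It suffices to consider the image of $\Se(N)$ on $\Gr_n$, for each $n$. For $V=\bigotimes_iE_i^{\otimes d_i}$ put $R=\bigotimes_i(\C^n)^{\otimes d_i}$, with the trivial action of $L$, and define
\[
f:R\times W_n\to V,\qquad f(\rho,\phi)=\Big(\bigotimes_i\phi_i^{\otimes d_i}\Big)(\rho).
\]
For general $V$ take a direct sum of such maps and compose it with the quotient map. The map $f$ is $L$-equivariant. For each fixed $\phi$ it is linear and surjective, so $f$ is smooth. Therefore the image of $\Se(N)$ in
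\[
K^L(R\times W_n)((q^{-1}))=K(\Gr_n)((q^{-1}))
\]
is $\Se(f^\dagger N)$.

Let $U$ be the product of $r$ copies of the upper triangular unipotent subgroup of $\GL_n$, acting on $W_n$ by precomposition with the inverse. It commutes with $L$. The orbits of $L\times U$ are the preimages of the Schubert cells of $\Gr_n$. Since $L$ acts freely, the stabilizers embed in $U$, and so they are connected. Theorem \ref{thm:orbits}, with $L'=L$, writes $\Se(f^\dagger N)$ as a combination of the classes $\Se$ of Schubert varieties with coefficients in $\N[q^{\pm1}]$. This proves the first claim.

For the second claim, apply Lemma \ref{lem:cell} to the subvariety $(Y\times W_n)/L$ of the vector bundle $(V\times W_n)/L$ over $\Gr_n$. The cells are the preimages of the Schubert cells. The lemma gives the symmetry, and it gives $a_\bl\in A\cap\N[q^{\pm1}]=\N[q]$.
\end{proof}

\begin{remark}
By Lemma \ref{lem:cell}, the numbers $(-1)^{|\bl|-\codim Y}a_\bl(0)$ are the coefficients of $\pi_*[\OO_{\widetilde Y}]$ in products of Grothendieck polynomials, where $\pi$ is an equivariant resolution. For $|\bl|=\codim Y$ the constants $a_\bl$ are the Schur coefficients of $[Y]$. The jet space $\bigoplus_{j=1}^k\Sym^jE_1\otimes E_2$ is a polynomial representation. Hence the theorem applies to the closure of every irreducible singularity class of maps, and extends the positivity of Thom polynomials \cite{PW} to all terms of their intersection motivic refinement.
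\end{remark}

\begin{example}\label{ex:cells}
Let $E$ be a line of weight $\alpha$, put $x=x_\alpha$, and let $Y=\{0\}\subset E^{\otimes d}$. This is the universal hypersurface of degree $d$. By \eqref{eq:fgl},
\[
\Se(Y)=x_{\alpha^d}=d\,x+\tbinom d2(1+q)\,x^2+\cdots.
\]
For $d=2$ the full series is $(2x+(1+q)x^2)/(1-qx^2)$. The matrix Schubert \emph{cell} $\Omega_j$ of codimension $j$ has motivic Segre class $\mS(\Omega_j)=(-x)^j(1+x)$ in the notation of \cite{FRW}. Thus
\[
\mS(Y)=-x_{\alpha^d}=d\,\mS(\Omega_1)+\Big(d-\tbinom d2(1+q)\Big)\mS(\Omega_2)+\cdots.
\]
For $d=1,2,4$ the second coefficient is $1$, $1-q$ and $-2-6q$. So no sign rule for the cells holds in this generality, not even at $q=0$ or $q=1$.
\end{example}

\section{Newton polytopes and torus representations}

Let a torus $\T$ act on $V=\C^n$ with arbitrary weights $\beta_1,\dots,\beta_n$. Consider the expressions
\begin{equation}\label{eq:kummer}
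\mu\cdot\prod_{i\in I}x_{\beta_i}\prod_{j\in J}(1+x_{\beta_j}),
\end{equation}
where $I,J\subset\{1,\dots,n\}$ are disjoint and $\mu$ is a character of $\T$ of the form $\prod_{j\in J}\beta_j^{\theta_j}$, with rational numbers $0<\theta_j<1$. For $J=\emptyset$ this means $\mu=1$. There are finitely many such expressions.

\begin{theorem}\label{thm:newton}
For every $\T$-equivariant mixed Hodge module $N$ on $V$, the class $\Se(N)$ is a combination of the expressions \eqref{eq:kummer} with coefficients in $\N[q^{\pm1}]$.
\end{theorem}

\begin{proof}
First we enlarge the torus. Suppose that $N$ is equivariant for a torus $\T'\supset\T$ acting diagonally, and fix $i$. Define $a:\C^*\times V\to V$ by multiplying the coordinate $z_i$ by $t$. Then $N'=\psi(a^\dagger N)$ is $\T'$-equivariant, and $\Se(N')=\Se(N)$ by Lemma \ref{lem:psi}.

The perverse sheaf of $N'$ is the Verdier specialization along $z_i=0$. By \cite{Ve} it is monodromic for the scaling of $z_i$, and its monodromy automorphism agrees, up to inversion, with that of the nearby cycles. Hence this automorphism is quasi-unipotent. The monodromy of monodromic sheaves commutes with all morphisms. So, by M1, it has finite order $m$ on each simple subquotient of $N'$. Such a subquotient is then equivariant for the action $z_i\mapsto s^mz_i$ of $\C^*$, and also for $\T'$. Repeating this for all $i$, we may assume that $N$ is simple, and equivariant both for $\T$ and for $(\C^*)^n$ acting by $m$-th powers, for some $m$.

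The support of $N$ is now a coordinate subspace $\{z_i=0,\ i\in I\}$. Splitting off the factor $\prod_{i\in I}x_{\beta_i}$ by \eqref{eq:functorial}, we may assume $I=\emptyset$. On the open torus of $V$, the module $N$ is a polarizable variation of Hodge structure which becomes constant after pullback by the $m$-th power map. Decompose its complexification according to Hodge types and characters of the deck group. Its filtered $\mathcal D$-module becomes a direct sum of modules $\OO\cdot z^{-\theta}$, where $\theta\in([0,1)\cap\Q)^n$, each with a filtration having a single jump.

Saito's formula along a normal crossing divisor \cite[\S3.b]{Sa2} states that the intermediate extension is generated, as a filtered $\mathcal D$-module, by the Deligne extension with residues in $(-1,0]$. So, up to shifts of the filtration, $\mathcal N$ is a direct sum of modules $\mathcal D\cdot z^{-\theta}$ with the filtrations $F_p\mathcal D\cdot z^{-\theta}$. The Lie algebra of $\T$ acts on $\mathcal N$ through vector fields, and the function $z_j$ has weight $1/\beta_j$. Thus the generator $z^{-\theta}$ has weight $\mu=\prod_j\beta_j^{\theta_j}$, and this must be a character of $\T$.

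Each summand is an exterior product of modules in one variable. For $\theta_j=0$ the factor is $\OO$. For $\theta_j>0$ it has $F_p=z_j^{-\theta_j-p}\OO$ for $p\ge0$. By \eqref{eq:x}, the series of the summand is a power of $q$ times $\mu\prod_{\theta_j>0}(1+x_{\beta_j})$.
\end{proof}

\begin{remark}
Suppose that no weight is trivial. After multiplication by $\lambda_{-q}(V^*)$, each expression \eqref{eq:kummer} has its Newton polytope inside that of $\lambda_{-1}(V^*)$. So for linear actions Theorem \ref{thm:newton} refines the containment of Newton polytopes in \cite[\S4]{FRW}.
\end{remark}

\begin{corollary}\label{cor:typeA}
Let $\T$ be the diagonal torus of $\GL_m$ or of $\mathrm{PGL}_m$, and suppose that all $\beta_i$ are roots. Then $\Se(N)$ is a combination of the products $\prod_{i\in I}x_{\beta_i}$, for $I\subset\{1,\dots,n\}$, with coefficients in $\N[q^{\pm1}]$.
\end{corollary}

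\begin{proof}
The roots $\beta_j$, $j\in J$, form the incidence matrix of a directed graph, and such a matrix is totally unimodular. Hence the nonempty polytope of those $\theta\in[0,1]^J$ which represent $\mu$ has an integral vertex. So $\mu=\prod_{j\in J'}\beta_j$ for some $J'\subset J$. By \eqref{eq:fgl}, the expression \eqref{eq:kummer} equals
\[
\prod_{i\in I}x_{\beta_i}\prod_{j\in J'}(1+qx_{\beta_j})\prod_{j\in J\setminus J'}(1+x_{\beta_j}).\qedhere
\]
\end{proof}

\section{Flag varieties and matrix Schubert varieties}

\subsection{Flag varieties}
Let $G$ be a semisimple group of adjoint type, let $B=\T\ltimes U$ be a Borel subgroup, and let $X=G/P$. The orbits of $U$ on $X$ are the Schubert cells, and we denote their closures by $X_w$. The weights of $\uu$ are the positive roots. Put $x_i=x_{\alpha_i}$ for the simple roots $\alpha_1,\dots,\alpha_r$, and $x^J=\prod_ix_i^{j_i}$ for $J\in\N^r$. Restriction to the fixed points shows that the equivariant classes $\Se(X_w)$ are linearly independent over $\Rep(\T)((q^{-1}))$.

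\begin{theorem}\label{thm:flag}
\leavevmode
\begin{enumerate}[(i)]
\item The nonequivariant classes $\Se(M)$ of mixed Hodge modules on $X$ are exactly the combinations of the $\Se(X_w)$ with coefficients in $\N[q^{\pm1}]$. For $M=\IC_Y$ the coefficient $a_w$ of $\Se(X_w)$ lies in $\N[q]$, and $a_w(q)=q^{\dim Y-\dim X_w}a_w(1/q)$.
\item For a $\T$-equivariant mixed Hodge module $M$ we have
\[
\Se(M)=\sum_wc_w\Se(X_w),\qquad c_w=\sum_Ja_{w,J}(q)\,x^J,\qquad a_{w,J}\in\N[q^{\pm1}].
\]
For $M=\IC_Y$ we have $a_{w,J}\in\N[q]$ and $a_{w,J}(q)=q^{d}a_{w,J}(1/q)$, where $d=|J|+\dim Y-\dim X_w$.
\item Each $c_w$ is also a finite combination, with coefficients in $\N[q^{\pm1}]$, of the expressions \eqref{eq:kummer} formed from the positive roots. In type $A$ it is such a combination of the products of $x_\beta$ over sets of positive roots.
\end{enumerate}
\end{theorem}

\begin{proof}
Stabilizers in $U$ are connected. Theorem \ref{thm:orbits}, with $L$ trivial and $R=0$, gives the positivity in (i). Conversely, every such combination is realized by a direct sum of Tate twists of the modules $\IC_{X_w}$. Schubert varieties have rational singularities, and Lemma \ref{lem:cell} gives the remaining claim of (i).

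Now take $L=\T$ and $L'$ trivial. Theorem \ref{thm:orbits} gives $c_w=\Se(N_w)$ for a $\T$-equivariant mixed Hodge module $N_w$ on $\uu$. So (iii) follows from Theorem \ref{thm:newton} and Corollary \ref{cor:typeA}. The simple roots identify $\T$ with $(\GL_1)^r$. Under this identification $\uu$ is a polynomial representation, and the atoms $\I_\bl$ are the monomials $x^J$. Theorem \ref{thm:atoms} gives the expansion in (ii).

For the last claim of (ii), restrict to $(X\times W_n)/\T$, a bundle over $(\PP^{n-1})^r$ with fiber $X$. Its cells are the bundles of Schubert cells over the cells of the base. The classes $\Se$ of their closures are the $x^J\Se(X_w)$ with all $j_i<n$. Apply Lemma \ref{lem:cell} to $(Y\times W_n)/\T$.
\end{proof}

\begin{remark}
At $q=0$ part (ii) reads
\[
\pi_*[\OO_{\widetilde Y}]=\sum_{w,J}(-1)^{\dim Y-\dim X_w}\,a_{w,J}(0)\prod_i(\alpha_i^{-1}-1)^{j_i}\,[\OO_{X_w}].
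\]
For $Y$ with rational singularities this is the sign rule of \cite{AGM} for $[\OO_Y]$, and (i) gives that of \cite{Br}. The coefficients with $d=0$ are those of the equivariant fundamental class, whose positivity is due to Graham \cite{Gra}.

Part (i) also shows that the choice of atoms is forced. The classes of mixed Hodge modules on $X$ form a free commutative monoid, and its indecomposable elements are the $q^j\Se(X_w)$.
\end{remark}

\begin{example}
Let $X=\PP^1$. Let $0$ be the point fixed by $B$, and let $\infty$ be the other fixed point of $\T$, with tangent weight $\alpha$. Restriction to the two fixed points gives
\[
\Se(\{\infty\})=\big(1+(1+q)x_\alpha\big)\,\Se(\{0\})+x_\alpha\,\Se(\PP^1).
\]
\end{example}

\subsection{Matrix Schubert varieties}
Let $B_n^-=\T\ltimes U$ be the lower triangular Borel subgroup of $\GL_n$, and let $\beta_1,\dots,\beta_n$ be the coordinates of $\T$. As in \cite[\S7]{FRW}, the group $\GL_k\times B_n^-$ acts on $\Hom(\C^k,\C^n)$, and its orbits are the matrix Schubert cells $\Omega_{k,n,J}$.

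\begin{theorem}\label{thm:matrix}
Let $M$ be a $\GL_k\times\T$-equivariant mixed Hodge module on $\Hom(\C^k,\C^n)$. Then
\[
\Se(M)=\sum_Jc_J\,\Se(\overline\Omega_{k,n,J}),
\]
where each $c_J$ is a combination of square-free monomials in the $x_{\beta_j/\beta_i}$, $i<j$, with coefficients in $\N[q^{\pm1}]$.
\end{theorem}

\begin{proof}
A $\GL_k$-orbit consists of the maps with a given image, and $U$ is transitive on the Schubert cells of the Grassmannians of $\C^n$. So the orbits of $\GL_k\times U$ are the $\Omega_{k,n,J}$. The stabilizer $\{(g,u):u\phi=\phi g\}$ of $\phi$ is open in an affine space, hence connected. Apply Theorem \ref{thm:orbits} with $L=\GL_k\times\T$ and $L'=\GL_k$. The factor $\GL_k$ acts trivially on $\uu$, and hence on the modules $N_\Omega$. Now use Corollary \ref{cor:typeA}.
\end{proof}

\section{Rigidity of Schubert varieties in Grassmannians}

In this section $X=\Gr_k(\C^n)$, $G=\GL_n$, $B\subset G$ is a Borel subgroup, and classes are nonequivariant.

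\begin{theorem}\label{thm:rigid}
Let $Y\subset X$ be a closed irreducible subvariety and let $Z\subset X$ be a Schubert variety. If $\ImC(Y)=\ImC(Z)$, then $Y=gZ$ for some $g\in G$.
\end{theorem}

\subsection{Conormal varieties}
We identify $T^*X$ with the set of pairs $(E,\xi)\in X\times\mathfrak g$ such that $\operatorname{im}\xi\subset E\subset\ker\xi$. Its projectivization $\mathcal P$ has projections $\pi:\mathcal P\to X$ and $m:\mathcal P\to\PP(\mathfrak g)$, and $\OO(1)$ is pulled back by $m$. For a closed irreducible $Y\subsetneq X$, let $\Lambda_Y\subset\mathcal P$ be the projectivized conormal variety and let $\widetilde\Lambda_Y$ be its normalization.

An element $\eta\in\mathfrak g$ defines the section $\operatorname{tr}(\eta\xi)$ of $\OO(1)$. This section vanishes on $\Lambda_Y$ if and only if the vector field of $\eta$ is tangent to $Y$, that is, if and only if $\eta$ lies in the Lie algebra of the stabilizer $G_Y$. Therefore
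\begin{equation}\label{eq:stab}
\dim G/G_Y\le h^0(\widetilde\Lambda_Y,\OO(1)).
\end{equation}

\begin{lemma}\label{lem:sections}
For a Schubert variety $Z\ne X$ equality holds in \eqref{eq:stab}.
\end{lemma}

\begin{proof}
We may assume that $Z$ is $B$-stable. Let $\mathcal V\subset\mathfrak g$ be the cone over $m(\Lambda_Z)$. It is irreducible, $B$-stable, and consists of matrices of square zero. The group $B$ has finitely many orbits on such matrices, and the closures in $\mathfrak g$ of these orbits are normal, by a theorem of Bender and Perrin \cite{BP}. So $\mathcal V=\overline{B\cdot\xi}$ for some $\xi\neq0$, and $\mathcal V$ is normal.

Pull back the $\C^*$-bundle $\mathcal V\setminus\{0\}\to\PP\mathcal V$ to $\widetilde\Lambda_Z$. The total space is irreducible. Its part over $B\cdot\xi$ is $B\times^{B_\xi}\Phi$, where $\Phi$ is the fiber of $\widetilde\Lambda_Z\to\PP\mathcal V$ over $[\xi]$. The centralizer $B_\xi$ is open in a linear space, hence connected. It follows that $\Phi$ is irreducible.

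Thus $\widetilde\Lambda_Z\to\PP\mathcal V$ is a proper surjection onto a normal variety with connected general fiber. By Stein factorization,
\[
H^0(\widetilde\Lambda_Z,\OO(1))=H^0(\PP\mathcal V,\OO(1)).
\]
Since the cone $\mathcal V$ is normal, all these sections are restrictions of linear forms on $\mathfrak g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
The class $\ImC(Y)$ determines $\dim Y$, as we saw in the proof of Lemma \ref{lem:cell}. So we may assume that $Y$ and $Z$ differ from $X$, and we have $\Se(Y)=\Se(Z)$.

The graded module $\gr^F$ of $\IC_Y$ defines a coherent sheaf $\mathcal F_Y$ on $\mathcal P$. For large $p$, the class $\pi_*[\mathcal F_Y(p)]$ is the coefficient of $q^{-p}$ in $\Se(Y)$. The bundles $(\pi^*\mathcal E)(p)$ with large $p$ span $K(\mathcal P)$. Hence, by Riemann--Roch, $\mathcal F_Y$ and $\mathcal F_Z$ have the same Chern character. Their fundamental cycles, which are the projectivized characteristic cycles, are therefore homologous. The first cycle is $\Lambda_Y+\Lambda'$, where $\Lambda'$ is an effective sum of conormal varieties. The second is $\Lambda_Z$, because intersection complexes of Schubert varieties in Grassmannians have irreducible characteristic cycles \cite{BFL}. Thus
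\begin{equation}\label{eq:cc}
[\Lambda_Y]+[\Lambda']=[\Lambda_Z]\quad\text{in }H_*(\mathcal P;\Q).
\end{equation}

Consider the $G$-orbit of a conormal variety in the Chow variety of $\mathcal P$. By Borel's theorem its closure contains a $B$-fixed cycle. The components of this cycle are $B$-stable and Legendrian, since the vanishing of the contact form passes to limits. So they are conormal varieties of $B$-stable Schubert varieties $Z'\ne X$.

The classes $[\Lambda_{Z'}]$ are linearly independent. Indeed, the class $\pi_*(c_1(\OO(1))^{c-1}\cap[\Lambda_{Z'}])$ equals $[Z']$ if $\codim Z'=c$, and vanishes if $\codim Z'>c$. We may take $Z$ to be $B$-stable. Degenerating all terms on the left of \eqref{eq:cc}, we conclude that $\Lambda'=0$, and that the cycle $\Lambda_Z$, with multiplicity one, lies in the closure of the orbit of $\Lambda_Y$.

Choose a smooth pointed curve $(C,0)$ and a map $C\setminus\{0\}\to G$, $t\mapsto g_t$, such that the cycles $g_t\Lambda_Y$ tend to $\Lambda_Z$. Let $\mathcal L\subset C\times\mathcal P$ be the closure of this family, and let $\widetilde{\mathcal L}$ be its normalization. Then $\widetilde{\mathcal L}$ is flat and projective over $C$, and its fibers over $t\ne0$ are copies of $\widetilde\Lambda_Y$.

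The special fiber of $\mathcal L$ is an irreducible, generically reduced Cartier divisor. So $\mathcal L$ is regular at its generic point. The special fiber $\widetilde{\mathcal L}_0$ is a Cartier divisor in a normal variety, so it is pure dimensional and has no embedded components. Hence $\widetilde{\mathcal L}_0$ is reduced and irreducible, and it is finite and birational over $\Lambda_Z$. Its normalization is thus $\widetilde\Lambda_Z$. By \eqref{eq:stab}, semicontinuity and Lemma \ref{lem:sections},
\begin{multline*}
\dim G/G_Y\le h^0(\widetilde\Lambda_Y,\OO(1))\le h^0(\widetilde{\mathcal L}_0,\OO(1))\\
\le h^0(\widetilde\Lambda_Z,\OO(1))=\dim G/G_Z .
\end{multline*}
The two ends are the dimensions of the orbits of $\Lambda_Y$ and $\Lambda_Z$. An orbit in the boundary of another orbit has smaller dimension. So the two orbits coincide, and $Y$ is a translate of $Z$.\qed

\begin{example}
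Let $X=\Gr_2(\C^4)$, let $Z$ be a Schubert divisor, and let $Y$ be a smooth hyperplane section. Then $[\OO_Y]=[\OO_Z]$. The two divisors have smooth general hyperplane sections, and their classes $\Se$ differ by a multiple of the class of a point. Their intersection cohomology is of Tate type, with Poincar\'e polynomials $1+q+q^2+q^3$ and $1+2q+2q^2+q^3$. Hence
\[
\Se(Y)=\Se(Z)+(q+q^2)\,\Se(\mathrm{pt}).
\]
The extra coefficient is nonnegative and palindromic, as in Theorem \ref{thm:flag}, and it is nonzero, as in Theorem \ref{thm:rigid}. It vanishes at $q=0$, so the class of the structure sheaf does not see it.
\end{example}

\end{document}
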